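\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\id}{\mathrm{id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title[Zollfrei deformations]{On the integrability and examples of \\ Zollfrei deformations of \\ compactified Minkowski space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

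\begin{abstract}
The integrability problem for Guillemin's Zollfrei deformations of the compactified Minkowski space $M_{2,1}$ is solved: every symmetric 2-tensor with zero integral along all the light rays is tangent to a smooth curve of Lorentzian metrics whose light rays are all closed. The same holds at any other Zollfrei metric of the same type. Cones are described by cone triples, the linearized equation is solved first among Finslerian cones, and the solution is then made Lorentzian by means of a fiberwise Hilbert transform.

For $M_{n,1}$ with $n\geq 3$, some infinitesimal deformations are shown to be obstructed, while all the spherically symmetric ones are integrable. As a further application, explicit analytic spacetimes which are not conformally flat, but where every light cone refocuses at the antipodal event, are given in each dimension $\geq 3$.
\end{abstract}
\maketitle

\tableofcontents

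\section{Introduction}

Compact spacetimes whose light rays are all closed were named {\em Zollfrei} by Guillemin. Their model is the compactified Minkowski space
\[
M_{n,1}=(\R\times S^n)/\langle\tau\rangle,\qquad \tau(t,x)=(t+\pi,-x),\qquad g_0=-dt^2+g_{S^n},
\]
and his monograph \cite{Gu89} is devoted to the deformations of $M_{2,1}$. The velocity $k$ of a curve of Zollfrei metrics must satisfy
\begin{equation}\label{e_inf}
\int_\gamma k(\dot\gamma,\dot\gamma)=0\qquad\hbox{for every closed lightlike geodesic $\gamma$},
\end{equation}
and the integrability problem asks whether each solution of \eqref{e_inf} is such a velocity. The corresponding question for the round 2-sphere goes back to Funk \cite{Fu} and was answered by Guillemin \cite{Gu76}. To the best of our knowledge, the Lorentzian one has remained open. It presents some difficulties of its own:
\begin{enumerate}[(i)]
\item rays close after half a great circle, so Riemannian Zoll metrics yield no non-trivial deformations (see Appendix \ref{s_a1}),
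\item the transform in \eqref{e_inf} is not elliptic, as it is blind to timelike singularities and degenerates at lightlike ones \cite{LOSU},
\item harmonic analysis is available at $g_0$, but a Nash--Moser scheme needs approximate inverses at all the nearby metrics,
\item when $n\geq 3$, the space of rays has a bigger dimension than the spacetime, and the problem becomes overdetermined.
\end{enumerate}

Our starting point is an idea of Javaloyes and S\'anchez \cite{JS}. They describe a cone structure, quadratic or not, by a {\em cone triple} $(\Omega,T,F)$, and they regard its cone geodesics as the trajectories of a time-dependent Zermelo navigation problem. When $F$ is allowed to be Finslerian, the linearized closing equation can be solved by inspection. So, the task is to turn a Finslerian solution into a Lorentzian one without changing its integrals along the rays. This will be achieved by applying twice the Hilbert transform of the indicatrices, following the commutator method of Pestov and Uhlmann \cite{PU}. Between the two applications one has to solve a transport equation along closed rays. It has no obstruction, because the rays of $M_{2,1}$ reverse the orientation. The outcome is the following (see Def. \ref{d_zoll} for the terminology).

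\begin{thm}[Integrability of Zollfrei deformations]\label{t_A}
Let $n\geq 2$.
\begin{enumerate}
\item If $n=2$, every infinitesimal Zollfrei deformation of any Zollfrei metric on $M_{2,1}$ is integrable (Th. \ref{t_main}).

In particular, $g_0$ admits an infinite-dimensional space of infinitesimal deformations whose non-zero elements lead to Zollfrei metrics which are not conformally flat (Cor. \ref{c_nonflat}).
\item If $n\geq 3$, then:
\begin{enumerate}
\item every spherically symmetric infinitesimal Zollfrei deformation of $g_0$ is integrable (Cor. \ref{c_sph}),
\item some infinitesimal Zollfrei deformations of $g_0$ are not integrable (Th. \ref{t_obs}).
\end{enumerate}
\end{enumerate}
\end{thm}

In the lift to $\R\times S^n$ of a Zollfrei metric, all the light emitted at an event $e$ is collected again at $\tau(e)$. For time-independent Riemannian media, such a {\em wiedersehen} property characterizes the round sphere \cite{Gr,Be,Ya}. The failure of this rigidity for time-dependent media can also be seen in closed form.

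\begin{thm}[Explicit wiedersehen spacetimes]\label{t_B}
Each smooth $\pi$-periodic function $b>0$ with mean value $1$ determines an explicit Zollfrei metric $g_b$ on $M_{n,1}$, $n\geq 2$, joined to $g_0$ by a Zollfrei deformation. If $b$ is a non-constant trigonometric polynomial, then:
\begin{enumerate}
\item $g_b$ is analytic and not conformally flat (Th. \ref{t_examples}),
\item $g_b$ yields an analytic Lorentzian M\"obius strip of non-constant curvature whose spacelike geodesics are all closed (Cor. \ref{c_mobius}).
\end{enumerate}
\end{thm}

The contents are distributed in the following way. In Section \ref{s2}, the Zollfrei condition and its linearization are written in terms of cone triples (Lemma \ref{l_dict}).

In Section \ref{s3}, the linearized equation is solved for $n=2$. We consider first Finslerian variations (\S\ref{s31}) and the Hilbert transform (Lemma \ref{l_hilbert}). Then, a right inverse is obtained, with an error controlled by the failure of the rays to close (Prop. \ref{p_inverse}).

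In Section \ref{s4}, this failure is encoded in a single function (Lemma \ref{l_gen}), and Hamilton's implicit function theorem gives the integrability (Th. \ref{t_main}).

In Section \ref{s5}, arbitrary dimensions are considered, including the explicit examples and a second order obstruction.

Appendix \ref{s_a1} contains a comparison with earlier work, and Appendix \ref{s_a2} states the facts on tame maps which are used.

\section{Zollfrei cone structures}\label{s2}

All the objects will be $C^\infty$. We put $M=M_{n,1}$, and tensors on $M$ are identified with $\tau$-invariant tensors on $\R\times S^n$.

\subsection{Deformations}
The one-form $dt$ is well defined on $M$, and it allows us to count the turns of a ray.

\begin{defi}\label{d_zoll}
A Lorentzian metric $g$ on $M$ is {\em admissible} if it is positive definite on $\ker dt$. Its inextendible lightlike geodesics will be called {\em rays}. Such a metric is {\em Zollfrei} if each ray closes up after one turn, that is, its lift to $\R\times S^n$ is invariant by $\tau$. In this case:
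\begin{enumerate}[(i)]
\item a {\em Zollfrei deformation} of $g$ is a family $g^s$ of Zollfrei metrics, smooth jointly in $s$ and the point, with $g^0=g$,
\item an {\em infinitesimal Zollfrei deformation} of $g$ is a symmetric 2-tensor $k$ on $M$ which satisfies \eqref{e_inf}, the integral being taken along one turn of an affinely parametrized ray,
\item such a $k$ is {\em integrable} if $k=\partial_s g^s|_{s=0}$ for some Zollfrei deformation.
\end{enumerate}
\end{defi}

Notice that all the metrics close to $g_0$ are admissible. Moreover, if the rays of $g_0$ are deformed continuously as closed curves, they keep closing after one turn.

\begin{exe}\label{ex_kernel}
Let $Y$ be a complex homogeneous polynomial of degree $l$ on $\R^{n+1}$, and let $m>l$ be an integer with $m-l$ even. The tensor
\begin{equation}\label{e_k}
k=\operatorname{Re}\big(e^{imt}\,Y(x)\big)\,dt^2
\end{equation}
is $\tau$-invariant. Along any ray of $g_0$, the function $e^{imt}Y$ is a trigonometric polynomial in $t$ with frequencies $m+l-2j$, $0\leq j\leq l$. These are even and non-zero, so $k$ is an infinitesimal Zollfrei deformation of $g_0$.
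\end{exe}

\subsection{Cone triples and their flows}\label{s22}
According to \cite[Th. 2.17]{JS}, a cone structure is determined by a one-form $\Omega$, a vector field $T$ with $\Omega(T)=1$ and a Finsler metric $F$ on $\ker\Omega$. Its lightlike vectors are $F(v)T+v$, where $0\neq v\in\ker\Omega$. We take $\Omega=dt$ and $T=\partial_t+W$, with $W$ tangent to $S^n$. This is a Zermelo problem with time-dependent metric $F$ and wind $W$, and the support function of its set of allowed velocities is
\begin{equation}\label{e_H}
H_t(x,p)=F^*(p)+p(W),
\end{equation}
where $F^*$ is the dual norm.

The cone is Lorentzian when $F^*(p)=\sqrt{q(p,p)}$ for a positive definite symmetric bilinear form $q$ on $(\ker dt)^*$. Let $\cV$ be the vector space of all the pairs $u=(q,W)$ on $M$, with $q$ symmetric, and let $\cU\subset\cV$ be the open subset where $q$ is positive definite. For $u\in\cU$, put
\[
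g_u=-dt^2+q^{-1}(dx-W\,dt,\,dx-W\,dt),\qquad r=\sqrt{q(p,p)}.
\]
Up to the sign, $g_u$ is the metric attached to the triple in \cite[Prop. 5.1]{JS}. By the lapse--shift decomposition, every admissible metric is written uniquely as $e^{\eta}g_u$, and $(\eta,u)\mapsto e^\eta g_u$ is a pointwise diffeomorphism. A variation $v=(\dot q,\dot W)\in\cV$ of $u$ produces the variation
\begin{equation}\label{e_hv}
h_v=\frac{\dot q(p,p)}{2r}+p(\dot W)
\end{equation}
of the Hamiltonian \eqref{e_H}.

The slit cotangent bundle of $S^n$ and its unit bundle will be regarded as
\[
\cT=\{(x,p)\in\R^{2n+2}: |x|=1,\ x\cdot p=0,\ p\neq 0\},\qquad N=\cT\cap\{|p|=1\}.
\]
Let $\iota(x,p)=(-x,-p)$, so that $H_{t+\pi}\circ\iota=H_t$. We denote by $\cS\equiv C^\infty(N)$ the space of the real functions on $\cT$ which are positive homogeneous of degree one in $p$. The Hamiltonian vector field $Y_\phi=\{\cdot,\phi\}$ of $\phi\in\cS$ is normalized by $\dot x=\partial_p\phi$. Thus, $(p\cdot dx)(Y_\phi)=\phi$.

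Let $\Phi_t$ be the flow of $H_t$, with $\Phi_0=\id$. By homogeneity and compactness, it is defined for all $t$ and preserves $p\cdot dx$. The {\em return map} of $u$ is
\[
\Psi=\iota\circ\Phi_\pi,\qquad \Psi(x,p)=(\hat x,\hat p).
\]
If $z(t)$ is a trajectory, then so is $\iota z(t+\pi)$. Therefore,
\begin{equation}\label{e_return}
\iota\circ\Phi_{t+\pi}=\Phi_t\circ\Psi,\qquad\qquad \hat p\cdot d\hat x=p\cdot dx .
\end{equation}

\subsection{The ray transform}
Let $\cF$ be the space of the real functions $f$ on $\R\times\cT$ with $f_t:=f(t,\cdot)\in\cS$ for all $t$. We call $f$ {\em even} or {\em odd}, and write $f\in\cF^+$ or $f\in\cF^-$, when $f_{t+\pi}\circ\iota=f_t$ or $f_{t+\pi}\circ\iota=-f_t$, respectively. Given $u\in\cU$, $f\in\cF$ and $\phi\in\cS$, define
\[
\tilde f_t=f_t\circ\Phi_t,\quad \cX f=\partial_tf+\{f,H\},\quad Rf=\int_0^\pi\tilde f_t\,dt,\quad \Delta\phi=\phi\circ\Psi-\phi .
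\]
The dependence on $u$ will usually be omitted. The operator $\cX$ preserves $\cF^\pm$, and $\widetilde{\cX f}=\partial_t\tilde f$. By \eqref{e_return},
\begin{equation}\label{e_parity}
f\in\cF^\pm\iff \tilde f_{t+\pi}=\pm\tilde f_t\circ\Psi\quad\forall t\in\R,
\end{equation}
and, in particular,
\begin{equation}\label{e_RX}
R\cX f=\Delta f_0\qquad\forall f\in\cF^+ .
\end{equation}

\begin{lemma}\label{l_dict}
Let $g=e^\eta g_u$ be admissible. Then:
\begin{enumerate}[(i)]
\item the rays of $g$, parametrized by $t$, are the projections of the curves $t\mapsto(t,\Phi_t(z))$, $z\in\cT$,
\item $g$ is Zollfrei if and only if $\Psi=\id$,
\item the variation of $\Psi$ in the direction $v\in\cV$ is $d\Psi(Y_{Rh_v})$,
\item if $g$ is Zollfrei and $k$ is its variation in the direction $(\dot\eta,v)$, then \eqref{e_inf} holds if and only if $Rh_v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lightlike pregeodesics do not depend on $\eta$. The dual metric of $g_u$ is $g_u^*=-(p_t+p(W))^2+r^2$, and the half of its null cone where $t$ increases is $p_t+H=0$. This gives $(i)$.

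For $(ii)$, the ray determined by $z$ is $\tau$-invariant if and only if $\Phi_t(\Psi(z))$ and $\Phi_t(z)$ have the same projection for all $t$. So, $\Psi=\id$ is sufficient. Conversely, $t=0$ gives $\hat x=x$ on $\cT$, and then $\hat p=p$ by \eqref{e_return}.

Part $(iii)$ is the formula of variation of constants, as each $\Phi_t$ is symplectic.

For $(iv)$, we have $k=e^\eta(\dot\eta\,g_u+\dot g_u)$. Affine parameters $\lambda'$ for $g$ and $\lambda$ for $g_u$ are related by $d\lambda'=e^\eta d\lambda$, so the integral in \eqref{e_inf} equals $\int\dot g_u(\dot\gamma,\dot\gamma)d\lambda$, computed for $g_u$. Along the flow of $g_u^*/2$ on $p_t+H=0$, one has $dt=r\,d\lambda$ and $\dot g_u(\dot\gamma,\dot\gamma)=-\dot g_u^*=-2rh_v$. Hence, the integral is $-2Rh_v(z)$.
\end{proof}

By parts $(ii)$--$(iv)$, the velocity of any Zollfrei deformation satisfies \eqref{e_inf}.

\section{From Finslerian to Lorentzian variations}\label{s3}

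In this section $n=2$, and $u\in\cU$ is arbitrary; in particular, $g_u$ need not be Zollfrei. Given $\phi\in\cS$, our aim is to solve $Rh_v=\phi$ up to terms containing $\Delta$.

\subsection{Finslerian variations and a transport equation}\label{s31}
Fix a function $\chi(t)$ with compact support in $(0,\pi)$ and integral $1$. For $\phi\in\cS$, let $\Sigma^\pm\phi$ be the unique element of $\cF^\pm$ such that
\[
(\Sigma^\pm\phi)_t=\chi(t)\,\phi\circ\Phi_t^{-1}\qquad\forall t\in[0,\pi].
\]
Clearly, $R\Sigma^\pm\phi=\phi$.

\begin{rem}\label{r_finsler}
Every $f\in\cF^+$ is a variation of the cone. Indeed, $r+sf$ is a Minkowski norm on each cotangent plane for small $s$, and its dual $F_s$ gives a cone triple $(dt,T,F_s)$ on $M$. So, $\Sigma^+\phi$ solves the linearized problem among Finslerian cones. When $\Psi=\id$, formula \eqref{e_RX} allows us to add to it any element of $\cX\cF^+$, and this freedom will be used to reach the form \eqref{e_hv}.
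\end{rem}

For a Zollfrei metric, an even function belongs to $\cX\cF^+$ only if its transform vanishes. Odd functions are not subject to such a restriction.

\begin{lemma}\label{l_transport}
Let $f\in\cF^-$, $\psi=Rf$ and $e=f+\frac12\Sigma^-\Delta\psi$. The function $w=\cG f$ defined by
\[
\tilde w_t=-\frac12\psi+\int_0^t\tilde e_{t'}\,dt'
\]
is odd and satisfies $\cX w=f+\frac12\Sigma^-\Delta\psi$.
\end{lemma}

\begin{proof}
The equation is immediate. As $e$ is odd, $\tilde w_{t+\pi}+\tilde w_t\circ\Psi$ does not depend on $t$, by \eqref{e_parity}. It vanishes at $t=0$, because
\[
\tilde w_\pi=-\tfrac12\psi+\psi+\tfrac12\Delta\psi=\tfrac12\psi\circ\Psi=-\tilde w_0\circ\Psi .
\]
So, $w$ is odd, again by \eqref{e_parity}.
\end{proof}

\subsection{The Hilbert transform of a triple}
Fix an orientation of $S^2$. Locally on $\R\times S^2$, choose a positive $F$-orthonormal frame $e_1,e_2$ of $\ker dt$, and write
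\[
p_1:=p(e_1)=r\cos\theta,\qquad p_2:=p(e_2)=r\sin\theta .
\]
Each $f\in\cF$ has an expansion $f=r\sum_{j\in\mathbb Z}f^j(t,x)e^{ij\theta}$, which converges locally in $C^\infty$. Its $j$-th term will be called the {\em $j$-th mode} of $f$. A change of positive frame adds a function of $(t,x)$ to $\theta$, so the modes are globally defined.

\begin{defi}
The {\em Hilbert transform} and the {\em mean} of $f\in\cF$ are
\[
\cH f=-i\,r\sum_{j\neq0}\operatorname{sgn}(j)\,f^je^{ij\theta},\qquad\qquad \Pi f=rf^0 .
\]
We denote by $\cP\subset\cF$ the space of the functions whose modes with $|j|\geq3$ vanish.
\end{defi}

On the unit circle, quadratic forms correspond to the modes $0,\pm2$, and linear forms to the modes $\pm1$. Therefore, $v\mapsto h_v$ is a bijection from $\cV$ onto $\cP\cap\cF^+$. Its inverse is given by
\begin{equation}\label{e_vh}
\dot q(p,p)=r\big(h(p)+h(-p)\big),\qquad 2\,p(\dot W)=h(p)-h(-p).
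\end{equation}

\begin{lemma}\label{l_hilbert}
The Hilbert transform satisfies:
\begin{enumerate}[(i)]
\item $\cH^2f=-f+\Pi f$,
\item $\cH$ interchanges $\cF^+$ and $\cF^-$, while $\Pi$ preserves them,
\item $[\cX,\cH]f:=\cX\cH f-\cH\cX f$ belongs to $\cP$, for all $f\in\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part $(i)$ is clear. For $(ii)$, the map $\iota$ sends the cotangent plane at $(t,x)$ isometrically onto the one at $\tau(t,x)$. As the antipodal map of $S^2$ reverses the orientation, $\iota$ changes $\theta$ into $-\theta$ plus a function of $(t,x)$. So, it interchanges the modes $j$ and $-j$.

For $(iii)$, the functions $\ell_a=\partial_tp_a+\{p_a,p(W)\}$, $a=1,2$, and $\ell_0=\{p_1,p_2\}$ are linear in $p$. Since $H=\sqrt{p_1^2+p_2^2}+p(W)$, the vector field $\cX$ satisfies
\[
\cX p_1=\ell_1+\ell_0\sin\theta,\qquad \cX p_2=\ell_2-\ell_0\cos\theta .
\]
Consequently,
\begin{gather*}
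\cX t=1,\qquad \cX x=W+\cos\theta\,e_1+\sin\theta\,e_2,\\
\frac{\cX r}{r}=\frac{\ell_1\cos\theta+\ell_2\sin\theta}{r},\qquad
\cX\theta=\frac{\ell_2\cos\theta-\ell_1\sin\theta-\ell_0}{r}.
\end{gather*}
All these expressions are independent of $r$, and they are trigonometric polynomials in $\theta$ of degree at most $2$. Thus, the $j$-th mode of $\cX f$ involves only the modes $j'$ of $f$ with $|j-j'|\leq2$. If $|j|\geq3$, all these $j'$ have the sign of $j$, and the $j$-th mode of $[\cX,\cH]f$ vanishes.
\end{proof}

\subsection{An approximate right inverse}
The two previous lemmas combine as follows.

\begin{prop}\label{p_inverse}
Given $\phi\in\cS$, put
\begin{equation}\label{e_def}
f=\Sigma^+\phi,\qquad\psi=R\cH f,\qquad w=\cG\cH f,\qquad h=\Pi f+[\cX,\cH]w .
\end{equation}
Then, $h=h_v$ for a unique $v=:V(u)\phi\in\cV$, which is linear in $\phi$, and
\begin{equation}\label{e_approx}
Rh=\phi+\Delta(\cH w)_0-\tfrac12R\cH\Sigma^-\Delta\psi .
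\end{equation}
In particular, $Rh=\phi$ whenever $g_u$ is Zollfrei.
\end{prop}

\begin{proof}
By Lemma \ref{l_hilbert} $(ii)$, $\cH f$ is odd. So, $w$ is well defined and odd, and both $\cH w$ and $h$ are even. By Lemma \ref{l_hilbert} $(iii)$, $h\in\cP$, which proves the first assertion. Lemmas \ref{l_transport} and \ref{l_hilbert} $(i)$ give
\[
\cH\cX w=-f+\Pi f+\tfrac12\cH\Sigma^-\Delta\psi,
\]
that is, $h=f+\cX(\cH w)-\frac12\cH\Sigma^-\Delta\psi$. Now, apply $R$ and use \eqref{e_RX}.
\end{proof}

\section{Integration of the infinitesimal deformations}\label{s4}

We keep $n=2$ and fix $u_*\in\cU$ whose return map is the identity.

\subsection{A generating function for the return map}
In order to work with a linear target space, consider
\[
\Lambda:\cU\to\cS,\qquad \Lambda(u)=-x\cdot\hat p .
\]

\begin{lemma}\label{l_gen}
There is a neighborhood $\cU_*$ of $u_*$ such that, for $u\in\cU_*$:
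\begin{enumerate}[(i)]
\item $\Psi-\id=\cB_u\Lambda(u)$ on $N$, where $\cB_u=(\cB^1_u,\cB^2_u):\cS\to C^\infty(N,\R^3\times\R^3)$ is a first order linear differential operator whose coefficients are smooth functions of the 1-jet of $\Psi$,
\item $\Lambda(u)=0$ if and only if $g_u$ is Zollfrei,
\item $D\Lambda(u)v=Rh_v+(\hat x-x)\cdot d\hat p\,(Y_{Rh_v})$, for all $v\in\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
From $\hat x\cdot\hat p=0$ and \eqref{e_return} we get $-\hat x\cdot d\hat p=p\cdot dx$, that is,
\begin{equation}\label{e_xdp}
-x\cdot d\hat p=p\cdot dx+(\hat x-x)\cdot d\hat p .
\end{equation}
By Lemma \ref{l_dict} $(iii)$, $D\Lambda(u)v=-x\cdot d\hat p\,(Y_{Rh_v})$, so \eqref{e_xdp} yields $(iii)$.

For $(i)$, consider at each $z=(x,p)\in N$ the linear map $\R^3\times\R^3\to T_z^*\cT\times\R^2$,
\[
(\delta_1,\delta_2)\mapsto\big(\delta_1\cdot d\hat p-\delta_2\cdot dx,\ \ (\hat x+x)\cdot\delta_1,\ \ \hat p\cdot\delta_1+x\cdot\delta_2\big).
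\]
It sends $(\hat x-x,\hat p-p)$ to $(d\Lambda(u)_z,0,0)$, by \eqref{e_xdp} and the equations of $\cT$. When $\Psi=\id$, the vanishing of its last two components means that $(\delta_1,\delta_2)$ is tangent to $\cT$, and the first component is then the contraction with the symplectic form. So, this map between 6-dimensional spaces is invertible for $u=u_*$. As $N$ is compact, it remains invertible for $u$ close to $u_*$. We define $\cB_u\ell$ at $z$ as the preimage of $(d\ell_z,0,0)$.

Part $(ii)$ follows from $(i)$, the homogeneity of $\Psi$ and Lemma \ref{l_dict} $(ii)$.
\end{proof}

\begin{prop}\label{p_quadratic}
After shrinking $\cU_*$, the maps $\Lambda$ and $(u,\phi)\mapsto V(u)\phi$ are smooth tame. Moreover, there is a smooth tame map $Q:\cU_*\times\cS\times\cS\to\cS$, bilinear in the last two variables, such that
\begin{equation}\label{e_quadratic}
D\Lambda(u)V(u)\phi=\phi+Q(u)\{\Lambda(u),\phi\}.
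\end{equation}
\end{prop}

\begin{proof}
Extend each $\varphi\in\cS$ to a fixed neighborhood of $N$ in $\R^6$ by
\[
\bar\varphi(x,p)=\varphi\big(x/|x|,\ p-(p\cdot x)x/|x|^2\big).
\]
For $u$ close to $u_*$ and $\ell\in\cS$, define $\Delta^\ell\varphi\in\cS$ by
\[
(\Delta^\ell\varphi)(z)=\int_0^1d\bar\varphi_{z+\lambda(\Psi(z)-z)}\big((\cB_u\ell)(z)\big)\,d\lambda,\qquad z\in N .
\]
This is bilinear in $(\ell,\varphi)$, and $\Delta^{\Lambda(u)}=\Delta$ by Lemma \ref{l_gen} $(i)$. With $\psi,w,h$ as in \eqref{e_def}, all of them linear in $\phi$, put
\[
Q(u)\{\ell,\phi\}=\Delta^\ell(\cH w)_0-\tfrac12R\cH\Sigma^-\Delta^\ell\psi+(\cB^1_u\ell)\cdot d\hat p\,(Y_{Rh}).
\]
Then, \eqref{e_quadratic} follows from \eqref{e_approx} and Lemma \ref{l_gen}.

For the tameness we use the facts (T1)--(T3) in Appendix \ref{s_a2}. The spaces $\cV$, $\cS$ and $\cF^\pm$ consist of the sections of vector bundles over compact manifolds. The $C^j$ norms on $\cF^\pm$ can be computed on $[0,\pi]\times N$.

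The map $u\mapsto H$ is a vector bundle operator. The flow $\Phi_t$ is determined by a flow on $N$ and a scale factor, whose logarithm is an integral along that flow. So, $\Phi_t$, $\Phi_t^{-1}$ ($0\leq t\leq\pi$) and $\Psi$ are smooth tame functions of $u$. The operators $\cX$, $R$, $\Delta$, $\Sigma^\pm$, $\cG$, $\cB_u$, $\Delta^\ell$ and \eqref{e_vh} are obtained from these by differential operators, compositions and integrations in a parameter. Hence, they are smooth tame jointly in $u$ and their arguments.

It remains to consider $\cH$ and $\Pi$. Let $\cH^\circ$ be the Hilbert transform of the round metric. It is a bounded Fourier multiplier for an isometric circle action on $N$. So, it commutes with $\partial_t$ and with the Laplacian of $N$, it is bounded on each Sobolev space of $N$, and it is a tame linear map by the Sobolev embedding. Let $A$ be the positive symmetric endomorphism of the cotangent planes such that $q(p,p)=|Ap|^2$. It depends pointwise and smoothly on $q$, and $\cH f=(\cH^\circ(f\circ A^{-1}))\circ A$. Therefore, $\cH$ is smooth tame in $(u,f)$, and the same argument applies to $\Pi$. Finally, $\Lambda$, $V$ and $Q$ are composites of the previous maps.
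\end{proof}

\subsection{The integrability theorem}
The group $O(3)$ acts on $M_{2,1}$ through $S^2$. Symmetries are included in the next statement because they will be needed in \S\ref{s51}.

\begin{thm}\label{t_main}
Let $g$ be a Zollfrei metric on $M_{2,1}$ and $k$ an infinitesimal Zollfrei deformation of $g$. Then, there exists a Zollfrei deformation $g^s$, $|s|<\epsilon$, of $g$ with $\partial_sg^s|_{s=0}=k$.

Moreover, if $g$ and $k$ are invariant by a closed subgroup $\Gamma\subset O(3)$, all the metrics $g^s$ can be chosen $\Gamma$-invariant.
\end{thm}

\begin{proof}
Write $g=e^\eta g_{u_*}$, and let $(\dot\eta,v)$ correspond to $k$. By Lemmas \ref{l_dict} and \ref{l_gen}, $\Lambda(u_*)=0$ and $D\Lambda(u_*)v=0$. For $y\in\cV$ and small $s\in\R$, put $u(s,y)=u_*+sv+s^2y$ and
\begin{multline*}
\mathcal A(s,y)=D\Lambda(u_*)y\\
+\int_0^1(1-\lambda)\,D^2\Lambda\big(u_*+\lambda s(v+sy)\big)\{v+sy,\,v+sy\}\,d\lambda .
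\end{multline*}
This map is smooth tame, and Taylor's formula gives $\Lambda(u(s,y))=s^2\mathcal A(s,y)$. Hence, $D_y\mathcal A(s,y)=D\Lambda(u(s,y))$ (for $s=0$, by continuity). Writing $u=u(s,y)$, formula \eqref{e_quadratic} becomes
\[
D_y\mathcal A(s,y)\,V(u)\phi=\phi+s^2Q(u)\{\mathcal A(s,y),\phi\}.
\]
In addition, $\mathcal A(0,y_0)=0$ for $y_0=-\frac12V(u_*)D^2\Lambda(u_*)\{v,v\}$. So, Th. \ref{t_hamilton} provides a smooth curve $y(s)$, $|s|<\epsilon$, with $\mathcal A(s,y(s))=0$. By Lemma \ref{l_gen} $(ii)$, the metrics
\[
g^s=e^{\eta+s\dot\eta}\,g_{u(s,y(s))}
\]
are Zollfrei. Clearly, $g^0=g$ and $\partial_sg^s|_{s=0}=k$.

For the last assertion, $\Lambda$ is $O(3)$-equivariant. So is $V$, since an orientation-reversing element only changes the sign of $\cH$, and the term $[\cX,\cH]\cG\cH f$ in \eqref{e_def} contains $\cH$ twice. Averaging over $\Gamma$ is a tame projection, so the subspaces of $\Gamma$-invariant elements of $\cV$ and $\cS$ are tame. On them, \eqref{e_quadratic} remains true if $Q$ is followed by this projection, and the previous argument applies.
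\end{proof}

\begin{rem}
No closeness to $g_0$ has been assumed. However, it is essential in Lemma \ref{l_hilbert} $(ii)$ that one turn reverses the orientation. So, we make no claim on those deformations of the double covering $S^1\times S^2$ which do not descend to $M_{2,1}$.
\end{rem}

\subsection{Non-trivial deformations}
Let us check that Th. \ref{t_main} does produce new conformal structures.

\begin{cor}\label{c_nonflat}
Let $k\neq0$ be a finite sum of tensors as in \eqref{e_k} on $M_{2,1}$, where each $Y$ is harmonic of degree $l\geq2$. Then, $k$ is tangent to a Zollfrei deformation $g^s$ of $g_0$, and $g^s$ is not conformally flat for small $s\neq0$.
\end{cor}

\begin{proof}
The deformation exists by Example \ref{ex_kernel} and Th. \ref{t_main}. Let $P=\mathrm{Ric}-\frac14\mathrm{Scal}\,g$ be the Schouten tensor and
\[
C(X,Z,Z')=(\nabla_XP)(Z,Z')-(\nabla_ZP)(X,Z')
\]
the Cotton tensor. It is enough to show that the derivative of $C$ at $s=0$ is not zero. This derivative depends only on $k=f\,dt^2$, so it can be computed with the metrics $-\nu^2dt^2+g_{S^2}$, where $\nu^2=1-sf$.

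For these metrics, the slices are totally geodesic. If $Z,Z'$ are vector fields on $S^2$, then $P(\partial_t,Z)=0$ and $\nabla_{\partial_t}Z$ is proportional to $\partial_t$. Therefore, $C(\partial_t,Z,Z')=\partial_t\big(P(Z,Z')\big)$. On the slices, $\mathrm{Ric}=g_{S^2}-\nu^{-1}\mathrm{Hess}\,\nu$. So, the derivative at $s=0$ of the trace-free part of $C(\partial_t,\cdot,\cdot)|_{TS^2}$ is the trace-free Hessian of $\frac12\partial_tf$ on $S^2$. This cannot vanish identically, because $\partial_tf\neq0$ has no spherical harmonics of degree $\leq1$.
\end{proof}

\section{Higher dimensions and examples}\label{s5}

\subsection{Spherically symmetric deformations}\label{s51}
Let $O(n)$ act on $S^n$ fixing the last coordinate $x_{n+1}$. Its invariant tensors on $M_{n,1}$ will be called {\em spherically symmetric}.

\begin{cor}\label{c_sph}
Let $g$ be a spherically symmetric Zollfrei metric on $M_{n,1}$, $n\geq2$. Then, all its spherically symmetric infinitesimal Zollfrei deformations are integrable.
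\end{cor}

\begin{proof}
The invariant symmetric 2-tensors on $\R\times S^n$ are those of the form
\[
a_1\,dt^2+a_2\,dt\,dx_{n+1}+a_3\,dx_{n+1}^2+a_4\,g_{S^n},
\]
where the $a_i$ are smooth functions of $(t,x_{n+1})\in\R\times[-1,1]$.\footnote{At the poles, use the coordinates $y=(x_1,\dots,x_n)$. Invariant functions, one-forms and symmetric 2-tensors are combinations of $1$, $y\cdot dy$, $(y\cdot dy)^2$ and $|dy|^2$, with coefficients smooth and even in $|y|$. These are smooth functions of $|y|^2$, also in the presence of parameters \cite{Wh}.} This description is independent of $n$. So, the restriction to a great 2-sphere through the poles is a bijection onto the $O(2)$-invariant symmetric 2-tensors on $M_{2,1}$, which respects smooth families.

For an invariant metric, the product of $\R$ and such a 2-sphere is the fixed set of an isometry and, thus, totally geodesic. Every ray is tangent to one of these submanifolds, and $O(n)$ permutes them transitively. Hence, both the Zollfrei property and \eqref{e_inf} hold on $M_{n,1}$ if and only if they hold on $M_{2,1}$. So, Th. \ref{t_main} with $\Gamma=O(2)$ gives the result.
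\end{proof}

\subsection{An explicit class of Zollfrei metrics}
The next construction is independent of the previous sections. Let $b:\R\to(0,\infty)$ be smooth and $\pi$-periodic, with $\int_0^\pi b=\pi$. The formula
\begin{equation}\label{e_rho}
\rho=\frac1\pi\int_0^\pi\arctan\frac{\sigma}{b(t)}\,dt
\end{equation}
defines an odd analytic diffeomorphism $\sigma\mapsto\rho$ from $\R$ onto $(-\pi/2,\pi/2)$. Let $\sigma(\rho)$ be its inverse. Writing the points of $S^n$ as $(\omega\cos\rho,\sin\rho)$, $\omega\in S^{n-1}$, define
\[
g_b=-dt^2+d\rho^2+\frac{1}{\sigma(\rho)^2+b(t)^2}\,g_{S^{n-1}} .
\]
When $b\equiv1$, one has $\sigma=\tan\rho$ and recovers $g_0$.

\begin{thm}\label{t_examples}
The tensor $g_b$ is a Zollfrei metric on $M_{n,1}$, which is analytic if so is $b$. It is joined to $g_0$ by the Zollfrei deformation associated with $1+s(b-1)$, $0\leq s\leq1$. If $b$ is a non-constant trigonometric polynomial, then $g_b$ is not conformally flat.
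\end{thm}

\begin{proof}
The map $\tau$ acts as $(t,\rho,\omega)\mapsto(t+\pi,-\rho,-\omega)$, and it preserves $g_b$. Put $\zeta=(\sigma^2+b^2)^{-1/2}$. Near the pole $\rho=\pi/2$, let $\varrho=\pi/2-\rho$ and $\varsigma=1/\sigma$. Then, \eqref{e_rho} reads
\[
\varrho=\frac1\pi\int_0^\pi\arctan\big(b(t)\varsigma\big)\,dt=\varsigma+O(\varsigma^3).
\]
So, $\varsigma$ is an odd analytic function of $\varrho$, and $\zeta^2=\varsigma^2/(1+b^2\varsigma^2)=\varrho^2+\varrho^4\xi$, where $\xi$ is an analytic function of $(\varrho^2,b(t))$. In the coordinates $y=\varrho\,\omega$,
\[
g_b=-dt^2+|dy|^2+\xi\,\big(|y|^2|dy|^2-(y\cdot dy)^2\big).
\]
This proves the regularity at the poles, which is also joint in the parameter $s$.

Consider a ray with non-zero angular momentum. We can assume that this momentum has norm $1$ and $\dot t>0$. Then, $\omega$ runs along a great circle, with angle $\vartheta$. The Hamiltonian $\frac12(-p_t^2+p_\rho^2+\sigma^2+b^2)$ separates, and
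\begin{equation}\label{e_sep}
\dot t^2=c^2+b(t)^2,\qquad\dot\rho^2=c^2-\sigma(\rho)^2,\qquad\dot\vartheta=\sigma(\rho)^2+b(t)^2,
\end{equation}
for a constant $c\geq0$. Assume $c>0$. The coordinate $t$ increases by $\pi$ along any affine interval of length $I=\int_0^\pi(c^2+b^2)^{-1/2}dt$. The coordinate $\rho$ oscillates in an even potential well. Using
\[
\frac{d\rho}{d\sigma}=\frac1\pi\int_0^\pi\frac{b\,dt}{b^2+\sigma^2},\qquad
\int_{-c}^c\frac{b\,d\sigma}{(b^2+\sigma^2)\sqrt{c^2-\sigma^2}}=\frac{\pi}{\sqrt{c^2+b^2}},
\]
its half-period $\int_{-c}^c(d\rho/d\sigma)(c^2-\sigma^2)^{-1/2}d\sigma$ is also equal to $I$. So, along such an interval, $(\rho,\dot\rho)$ changes into $(-\rho,-\dot\rho)$. By the same identities, $\vartheta$ increases by
\[
\int_0^\pi\Big(b-\frac{b^2}{\sqrt{c^2+b^2}}\Big)dt+\int_0^\pi\frac{b^2\,dt}{\sqrt{c^2+b^2}}=\int_0^\pi b\,dt=\pi .
\]
Thus, the ray is $\tau$-invariant. The rays considered are dense, so $g_b$ is Zollfrei.

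Finally, away from the poles, $g_b$ is conformal to the product of $S^{n-1}$ and the surface with metric $\zeta^{-2}(d\varrho^2-dt^2)$. Let $\kappa$ be the curvature of this surface. On the directions of $S^{n-1}$, the Schouten tensor of the product is $g_{S^{n-1}}$ multiplied by a non-constant affine function of $\kappa$. So, if $g_b$ is conformally flat, the vanishing of the Cotton tensor implies that $\kappa$ is constant. Now, expand $\sigma^2=\varrho^{-2}+\lambda_0+\lambda_1\varrho^2+O(\varrho^4)$, and put $\mu(t)=b(t)^2+\lambda_0$. Then,
\begin{align*}
\log\zeta&=\log\varrho-\tfrac12\mu\varrho^2+\big(\tfrac14\mu^2-\tfrac12\lambda_1\big)\varrho^4+O(\varrho^6),\\
\kappa&=\zeta^2(\partial_\varrho^2-\partial_t^2)\log\zeta=-1+\big(\tfrac12\mu''+3\mu^2-5\lambda_1\big)\varrho^4+O(\varrho^6).
\end{align*}
If $\mu$ is a non-constant trigonometric polynomial, the highest frequency of $\mu^2$ cannot cancel, and $\kappa$ is not constant.
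\end{proof}

\begin{cor}\label{c_mobius}
Let $b$ be a non-constant trigonometric polynomial as above. On the M\"obius strip obtained from $\R\times(-\pi/2,\pi/2)$ by identifying $(t,\rho)\sim(t+\pi,-\rho)$, the analytic metric $(\sigma^2+b^2)(dt^2-d\rho^2)$ has non-constant curvature. All its spacelike geodesics are simple and closed, with length $\pi$.
\end{cor}

\begin{proof}
Up to a reparametrization, these geodesics are the curves $(t,\rho)$ in \eqref{e_sep}, and $\vartheta$ is their arc length. So, the previous proof applies.
\end{proof}

\subsection{A second order obstruction}
In spite of Cor. \ref{c_sph}, Th. \ref{t_main} does not extend to any higher dimension.

\begin{thm}\label{t_obs}
Let $n\geq3$. For all the even integers $m\geq6$, with at most four exceptions, the infinitesimal Zollfrei deformation
\[
k=\operatorname{Re}\big(e^{imt}(x_1+ix_2)^4\big)\,dt^2
\]
of $g_0$ is not integrable.
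\end{thm}

\begin{proof}
Put $E=|p|$. In this proof, the tilde and $R$ refer to the flow $\Phi_t$ of $E$, for which $x(t)=x\cos t+(p/E)\sin t$ and $\Phi_\pi=\iota$. Assume that $k$ is integrable. After multiplying $s$ by a non-zero constant, the Hamiltonians \eqref{e_H} of the deformation are $E+sh+s^2h'+O(s^3)$, where
\[
h=32\,E\operatorname{Re}\big(e^{imt}(x_1+ix_2)^4\big).
\]
As the first variation of $q$ is proportional to $q$, the function $h'$ is also of the form \eqref{e_hv}. So, on $N$, it is a polynomial in $p$ of degree at most $2$.

The flow of the deformed Hamiltonian is $\Phi_t\circ\Theta_t$, where $\Theta_t$ is the flow of $K_t=s\tilde h_t+s^2\tilde h'_t+O(s^3)$. The Zollfrei condition means $\Theta_\pi=\id$. For any function $\varphi$ on $\cT$,
\[
\varphi\circ\Theta_\pi=\varphi+\int_0^\pi\{\varphi,K_t\}\,dt+\int_0^\pi\!\!\int_0^t\{\{\varphi,K_t\},K_{t'}\}\,dt'dt+O(s^3).
\]
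Since $Rh=0$, the part of the last integrand which is symmetric in $(t,t')$ does not contribute at order $s^2$. By the Jacobi identity and homogeneity, the terms of this order give
\begin{equation}\label{e_second}
Rh'+\frac12\int_0^\pi\!\!\int_0^t\{\tilde h_t,\tilde h_{t'}\}\,dt'dt=0 .
\end{equation}
Let $a_\pm=E(x_1+ix_2)\mp i(p_1+ip_2)$, where $p_1,p_2$ are now Cartesian components. Then, $(x_1+ix_2)\circ\Phi_t=(a_+e^{it}+a_-e^{-it})/2E$, and
\[
\tilde h_t=2\operatorname{Re}\sum_{j=0}^4c_j\,e^{i(m+4-2j)t},\qquad c_j=\binom4jE^{-3}a_+^{4-j}a_-^j .
\]
These frequencies are positive, even and distinct. So, \eqref{e_second} becomes
\begin{equation}\label{e_second2}
Rh'+\pi\sum_{j=0}^4\frac{i\{c_j,\bar c_j\}}{m+4-2j}=0 .
\end{equation}

Let $N_3\subset N$ be the unit bundle of $S^3\subset\R^4\times\{0\}$, with its $SO(4)$-invariant probability measure. Both are preserved by $\Phi_t$. On $N_3$, put
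\[
L=x_1p_2-x_2p_1,\quad L'=x_3p_4-x_4p_3,\quad\alpha=1+L+L',\quad\beta=1+L-L'.
\]
The self-dual and anti-self-dual parts of $x\wedge p$ are independent and uniformly distributed on two 2-spheres, with height functions $L+L'$ and $L-L'$. Thus, $(\alpha,\beta)$ is uniformly distributed on $[0,2]^2$.

Let $U=P_4(\alpha-1)$, where $P_4$ is the Legendre polynomial of degree $4$. This function is invariant by $\Phi_t$. Moreover, $\alpha-1$ is the product of $p$ and the unit tangent vector $(-x_2,x_1,-x_4,x_3)$. So, $U$ is a spherical harmonic of degree $4$ on each fiber of $N_3$, and it is orthogonal to every $h'_t$. Therefore, $\int_{N_3}U\,Rh'=0$, and \eqref{e_second2} gives
\begin{equation}\label{e_rational}
\sum_{j=0}^4\frac{\gamma_j}{m+4-2j}=0,\qquad\hbox{where}\quad\gamma_j=\int_{N_3}i\,U\{c_j,\bar c_j\}.
\end{equation}
The numbers $\gamma_j$ do not depend on $m$. If $\gamma_0\neq0$, then \eqref{e_rational} has at most four solutions $m$, as required.

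To compute $\gamma_0$, recall that $\{x_i,p_j\}=\delta_{ij}-x_ix_j$ and $\{p_i,p_j\}=x_jp_i-x_ip_j$ on $\cT$. These relations yield
\[
\{a_+,E\}=ia_+,\qquad\{a_+,\bar a_+\}=4i(E+L).
\]
As $x,p$ are orthonormal on $N_3$, the Gram determinant of their last two components is $L'^2=1-(x_1^2+x_2^2+p_1^2+p_2^2)+L^2$. So, $|a_+|^2=(1+L)^2-L'^2=\alpha\beta$, and
\[
\{c_0,\bar c_0\}=64i(1+L)|a_+|^6-24i|a_+|^8=8i\,\alpha^3\beta^3(4\alpha+4\beta-3\alpha\beta)
\]
on $N_3$. Only the terms in $\alpha^4$ survive the integration against $P_4(\alpha-1)$. Hence, $\gamma_0$ is a non-zero multiple of $\int_0^2\beta^3(4-3\beta)\,d\beta=-16/5$.
\end{proof}

\appendix

\section{Related deformation problems}\label{s_a1}

Next, the closest previous results are discussed, together with the origin of the tools used above.

\subsection{Guillemin's Zollfrei manifolds}
The notion of Zollfrei metric, the linearized condition \eqref{e_inf} and the analysis of the corresponding transform on $M_{2,1}$ come from \cite{Gu89}. We claim no novelty for the linear theory at $g_0$, such as the existence of the kernel in Example \ref{ex_kernel}. Our contribution for $n=2$ is the inverse in Prop. \ref{p_inverse}, which is defined for every admissible metric, and the resulting smooth integration of the whole kernel. Guillemin's conjecture on the topology of Zollfrei 3-manifolds is a different question, and it was disproved by Suhr \cite{Su}.

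\subsection{Zoll and wiedersehen metrics}
Funk's infinitesimal deformations of $S^2$ were integrated in \cite{Gu76} by a Nash--Moser argument, and LeBrun and Mason gave a twistor approach to Zoll surfaces \cite{LM}. On $S^n$, $n\geq3$, there are Weinstein's rotationally symmetric examples \cite[Ch. 4]{Be} and Kiyohara's second order obstructions \cite{Ki84}. They are the models for Cor. \ref{c_sph} and Th. \ref{t_obs}. None of the non-trivial Riemannian deformations descends to the projective space, because of the theorems of Green \cite{Gr} and of Berger, Kazdan, Weinstein and Yang \cite{Be,Ya}. So, they do not deform $M_{n,1}$.

\subsection{Mounoud--Suhr's surfaces}
Lorentzian surfaces with a Killing field whose spacelike geodesics are all closed were constructed in \cite{MS}, including M\"obius strips of non-constant curvature. We are not aware of previous analytic examples of such strips. The ones in Cor. \ref{c_mobius} are Liouville surfaces, and the method of matching their two periods is familiar from the Riemannian case \cite{Ki91}.

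\subsection{The analytic tools}
The description of cone geodesics by time-dependent navigation is taken from \cite[\S6.3]{JS}. Its relation with paths of contactomorphisms was developed by Hedicke \cite{He} (see also \cite[\S3.2]{Sa}). Fourier analysis on the fibers goes back to \cite{GK}, and Lemma \ref{l_hilbert} $(iii)$ is a time-dependent version of the commutator formula in \cite{PU}. Hamilton's theorem with quadratic error has already been applied to a Zoll-type problem by Ambrozio, Marques and Neves \cite{AMN}.

\section{Tame maps}\label{s_a2}

We use the terminology of \cite{Ha}, and the following standard facts.

\begin{enumerate}[(T1)]
\item The smooth sections of a vector bundle over a compact manifold, possibly with boundary, form a tame space. So does any tame direct summand of a tame space \cite[\S II.1.3]{Ha}.
\item Non-linear differential operators, the composition of maps and the inversion of diffeomorphisms are smooth tame. So are the composites of smooth tame maps \cite[\S II.2]{Ha}. Integration in a parameter is a tame linear map.
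\item The flow $\Phi_t$, $0\leq t\leq\pi$, of a time-dependent vector field $Z$ on a compact manifold without boundary is a smooth tame function of $Z$.
\end{enumerate}

Let us justify (T3). On a $C^1$-bounded set of vector fields, Gronwall's lemma bounds $\Phi$ in $C^1$. Then, the tame estimate for compositions reads $\|Z_t\circ\Phi_t\|_{C^j}\leq C_j(1+\|Z\|_{C^j}+\|\Phi_t\|_{C^j})$. A second application of Gronwall's lemma gives $\|\Phi_t\|_{C^j}\leq C_j'(1+\|Z\|_{C^j})$, and the derivatives in $t$ are estimated inductively from the equation. The derivative of $\Phi_t$ in the direction $\dot Z$ is
\[
d\Phi_t\int_0^t(d\Phi_{t'})^{-1}(\dot Z_{t'}\circ\Phi_{t'})\,dt'.
\]
By (T2), this is a smooth tame function of $(\Phi,\dot Z)$. So, all the higher derivatives are tame, by induction.

\begin{thm}[{Hamilton \cite[Part III, Th. 3.3.1]{Ha}}]\label{t_hamilton}
Let $\mathcal E_1,\mathcal E_2,\mathcal E_3$ be tame spaces, $\mathcal O\subset\mathcal E_1\times\mathcal E_2$ an open subset, and $\mathcal A:\mathcal O\to\mathcal E_3$ a smooth tame map with $\mathcal A(s_0,y_0)=0$. Assume that there are smooth tame maps $V:\mathcal O\times\mathcal E_3\to\mathcal E_2$ and $Q:\mathcal O\times\mathcal E_3\times\mathcal E_3\to\mathcal E_3$, respectively linear and bilinear in the variables in $\mathcal E_3$, such that
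\[
D_y\mathcal A(s,y)\,V(s,y)\phi=\phi+Q(s,y)\{\mathcal A(s,y),\phi\}
\]
for all $(s,y)\in\mathcal O$ and $\phi\in\mathcal E_3$. Then, there is a smooth tame map $s\mapsto y(s)$, defined on a neighborhood of $s_0$, with $\mathcal A(s,y(s))=0$.
\end{thm}

\end{document}
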